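\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nobreak\bigskip}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\large FIXED POINTS AND TWISTED CONJUGACY FOR ARBITRARY\\
ENDOMORPHISMS OF A FREE METABELIAN GROUP}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\begin{quotation}\noindent{\sc Abstract.}
We describe the fixed point group of an arbitrary endomorphism of a free
metabelian group of finite rank, and give algorithms that compute this group and
solve the twisted conjugacy problem. The earlier algorithms required the
endomorphism to be identical in the abelianization. We then show that neither
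algorithm extends to all finitely generated metabelian groups. The same
construction gives a finitely generated abelian-by-nilpotent group with
unsolvable conjugacy problem.
\end{quotation}}

{\renewcommand{\thefootnote}{}\footnotetext{{\it 2020 Mathematics Subject
Classification:} Primary 20F10, secondary 20F16, 20E36.}}

\sect{1. Introduction}

Let $M=M_n$ be the free metabelian group with free generators $x_1,\dots,x_n$,
$n\ge2$. Put $A=M/M'$ and $R=\Z A$, and write $\bar g$ for the image of $g\in M$
in $A$. An endomorphism $\varphi$ of $M$ induces an endomorphism $\sigma$ of $A$,
and hence of $R$. It is an {\it IA-endomorphism} if $\sigma$ is the identity.

Shpilrain \cite{Sh} studied the fixed points of an IA-endomorphism by means of
its abelianized Jacobian matrix $J$. He proved that $J-I$ is singular, and that
$M'$ contains a non-trivial fixed point whenever $J-I$ has rank at most $n-2$. He
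also gave an algorithm detecting non-trivial fixed points of an IA-endomorphism.
Kassabov \cite{Ka} showed that for $n\ge3$ even an IA-automorphism may have none.

Ventura and Roman'kov \cite{VR} considered the {\it twisted conjugacy problem},
which asks whether $\varphi(g)u=wg$ has a solution $g$. They solved it for
endomorphisms of a finitely generated metabelian group $G$ that are identical
modulo an abelian normal subgroup containing $G'$. For $G=M$, these are precisely
the IA-endomorphisms. Arbitrary endomorphisms have been handled in polycyclic
metabelian groups \cite{VR} and in the groups $BS(1,n)$ \cite{Roy}.

In this paper we remove the IA hypothesis. Let $B$ and $P$ be the subgroups of
fixed and of periodic elements of $\sigma$ in $A$, and let $S$ be the ring of
elements of $R$ fixed by $\sigma$. Then $\Z B\subseteq S\subseteq\Z P$, since
$\sigma$ permutes the support of any element that it fixes.

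\head{Theorem 1.1.} Let $\varphi$ be any endomorphism of $M_n$. Put
$H=\Fix\varphi$, and let $\bar H$ be the image of $H$ in $A$. Then:

\smallskip\noindent{\bf (i)} One can compute a finite set $Y\subset A$ such that
the abelianized Fox derivatives of all elements of $H$ are supported in $YP$.

\smallskip\noindent{\bf (ii)} $H\cap M'$ is a finitely generated torsion-free
$S$-module of rank at most $n-1$.

\smallskip\noindent{\bf (iii)} $H$ is finitely generated if and only if
$H\cap M'=1$ or $\bar H$ has finite index in $P$.

\smallskip
In particular, if no eigenvalue of $\sigma$ is a root of unity, then $H$ is free
abelian of rank at most $n-1$.

\head{Theorem 1.2.} There are algorithms which, given $n$ and an arbitrary
endomorphism $\varphi$ of $M_n$, do the following.

\smallskip\noindent{\bf (i)} Compute finite sets generating $H\cap M'$ as an
$S$-module and $H$ modulo $H\cap M'$. Decide whether $H$ is trivial and whether
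it is finitely generated, and in the latter case find generators.

\smallskip\noindent{\bf (ii)} Given $u,w\in M_n$, decide whether
$\varphi(g)u=wg$ has a solution $g\in M_n$, and find one if it does.

\medskip
Fox calculus turns the equation $\varphi(g)=g$ into a system $v=\sigma(v)J$ over
$R$. In the IA case this system is linear. In general it is a system of
difference equations in several variables, and the task is to bound the supports
of its solutions (Theorem 3.1). Part of this is done by comparing extreme terms,
as is customary for Mahler equations and in difference fields; see
\cite{CDDM,ABPS}. The main difficulty comes from eigenvalues of $\sigma$ that
have modulus 1 but are not roots of unity. We treat these by a rank argument.

For IA-endomorphisms, it is shown in \cite{Sh} that a finitely generated fixed
point group has rank $0$, $1$, or at least $n$. The possibilities that arise when
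$J-I$ has rank $n-1$ are left there without a matrix criterion. Both points are
easily settled. Let $\xi$ be the column $(\bar x_1-1,\dots,\bar x_n-1)^t$.

\head{Corollary 1.3.} Let $\varphi$ be an IA-endomorphism of $M_n$ other than the
identity.

\smallskip\noindent{\bf (i)} If $H$ is finitely generated, then it is trivial or
infinite cyclic.

\smallskip\noindent{\bf (ii)} Let $J-I$ have rank $n-1$. Take a row $w\in R^n$
with coprime entries and $w(J-I)=0$, and put $\delta=w\xi$. If $\delta=0$, then
$H$ is a free cyclic $R$-submodule of $M'$. If $\delta\ne0$, then $H\cap M'=1$,
and $H\neq1$ if and only if $\delta$ is, up to a unit, a product of distinct
cyclotomic polynomials in one primitive element of $A$.

\medskip
In a free group of rank $n$, the fixed point group of an endomorphism has rank at
most $n$ \cite{BH,IT}. In $M_n$ there is no such bound, even among finitely
generated fixed point groups.

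\head{Proposition 1.4.} For every $n\ge4$ and every $k$, there is an endomorphism
of $M_n$ whose fixed point group is finitely generated, but cannot be generated
by $k$ elements.

\medskip
In view of \cite{VR}, one would like Theorem 1.2 to hold in all finitely
generated metabelian groups. It does not, even for automorphisms of a single
group.

\head{Theorem 1.5.} There is a finitely generated torsion-free metabelian group
$G$ with the following properties.

\smallskip\noindent{\bf (i)} For a certain automorphism $\varphi$ of $G$, no
algorithm decides, given $h\in G$, whether $\varphi(g)=hg$ has a solution.

\smallskip\noindent{\bf (ii)} No algorithm decides, given an automorphism of $G$,
whether its fixed point group is abelian.

\medskip
The proof realizes a system of linear partial differential equations inside an
automorphism. That polynomial solutions of such equations encode Hilbert's tenth
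problem is known; see \cite{AP}. Hilbert's tenth problem was applied to equations
in free metabelian groups by Roman'kov \cite{Ro}.

\head{Corollary 1.6.} {\bf (i)} There is a finitely generated group with
unsolvable conjugacy problem which is an extension of an abelian group by a
nilpotent group of class 2.

\smallskip\noindent{\bf (ii)} For all large $n$, there are endomorphisms
$\psi_1,\psi_2$ of $M_n$ such that no algorithm decides, given $h\in M_n$,
whether $\psi_2(g)=h\psi_1(g)$ has a solution.

\medskip
Part (i) answers in the negative Remeslennikov's question on the conjugacy
problem for finitely generated abelian-by-polycyclic groups
\cite[Problem (S6)]{BMS}. For finitely generated metabelian groups that problem
is solvable, by Noskov \cite{No}. Part (ii) shows that Theorem 1.2(ii) does not
extend to pairs of endomorphisms. We do not settle the following.

\head{Problem.} Can one decide whether an endomorphism of an arbitrary finitely
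generated metabelian group has a non-trivial fixed point?

\sect{2. Preliminaries}

For $g\in M$, let $D(g)\in R^n$ be the row of abelianized Fox derivatives of $g$.
The matrix $J$ has rows $D(\varphi(x_i))$. We put $[g,h]=ghg^{-1}h^{-1}$. The
ring $R$ acts on $M'$ by extending $c^{\bar g}=gcg^{-1}$ linearly. The support of
a row or matrix over $R$ is the union of the supports of its entries.

The first lemma collects the basic facts about Fox derivatives and the Magnus
embedding \cite{Fox,Ba,RS}.

\head{Lemma 2.1.} For $g,h\in M$,
$$D(gh)=D(g)+\bar gD(h),\qquad D(g)\xi=\bar g-1,\qquad
D(\varphi(g))=\sigma(D(g))J.$$
The map $D$ is a bijection of $M$ onto $\{v\in R^n: 1+v\xi\in A\}$. It restricts
to an isomorphism of $R$-modules from $M'$ onto $\{v\in R^n:v\xi=0\}$.

\medskip
Over a finitely presented commutative ring, one can decide membership in
submodules of finitely presented modules, and compute syzygies and annihilators
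\cite{BCM}. Gr\"obner bases over $\Z$ also allow elimination of variables
\cite{AL}. We use these facts in the following form.

\head{Lemma 2.2.} Let $S_0\subseteq S_1$ be subrings of $R$, and let $L$ be an
$S_1$-submodule of $R^m$, each given by finitely many generators. Given
$w_1,\dots,w_k\in R^m$, one can compute a finite generating set of the
$S_0$-module $\{(s_i)\in S_0^k:\sum s_iw_i\in L\}$.

\medskip
Indeed, compute the syzygies over $R$ of the $w_i$ and the generators of $L$.
Contract this module to $S_1$ by elimination, project it to the first $k$
coordinates, and contract the result to $S_0$.

We also need a result of Noskov \cite{No} (see also \cite{BCR}): {\it given
finitely many units of a finitely presented commutative ring, one can compute
generators for the group of multiplicative relations among them.}

\head{Lemma 2.3.} Given a finitely presented $\Z B$-module and two of its
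elements $e,e'$, one can decide whether $te=e'$ for some $t\in B$, and compute
the stabilizer of $e$ in $B$.

\head{Proof.} The relations among a basis of $B$ in the ring
$\Z B/\operatorname{Ann}(e)$ give the stabilizer. If $e$ and $e'$ generate
different submodules, there is no $t$. Otherwise $e'=se$ for a unit $s$ of this
ring. The relations among $s$ and a basis of $B$ show whether $s$ lies in the
image of $B$. \eop

\sect{3. Proofs}

Theorems 1.1 and 1.2 rest on the following statement, in which $A$, $\sigma$ and
$J$ need not come from an endomorphism of $M$.

\head{Theorem 3.1.} Let $\sigma$ be an endomorphism of a free abelian group $A$
of finite rank, let $P$ be its subgroup of periodic elements, and let $J$ be an
$m\times m$ matrix over $\Z A$. One can compute a finite set $Y\subset A$ such
that every solution $v\in(\Z A)^m$ of
\begin{equation}\label{sys}
v=\sigma(v)J
\end{equation}
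is supported in $YP$.

\head{Proof.} Put $J_k=\sigma^{k-1}(J)\cdots\sigma(J)J$ and $J_0=I$. Every
solution satisfies $v=\sigma^k(v)J_k$. Hence
$\sigma^i(v)=\sigma^m(v)\,\sigma^i(J_{m-i})$ for $0\le i\le m$. For each $j$, the
$j$th columns of these $m+1$ matrices $\sigma^i(J_{m-i})$ are linearly dependent
over $\Z A$. So we can compute $b_0,\dots,b_m\in\Z A$, depending on $j$ and not
all zero, such that the coordinate $f=v_j$ of every solution satisfies
\begin{equation}\label{scalar}
b_0f+b_1\sigma(f)+\dots+b_m\sigma^m(f)=0.
\end{equation}

We use induction on the rank of $A$. If $P=A$, take $Y=\{1\}$. Otherwise it is
enough to compute a $\sigma$-invariant subgroup $A_1\supseteq P$ of smaller rank
and a finite set $Y_1$ such that all solutions are supported in $Y_1A_1$. To see
this, assume that the elements of $Y_1$ lie in distinct cosets of $A_1$, and
write $v=\sum_{y\in Y_1}yv_y$ with $v_y\in(\Z A_1)^m$. Let $y'J_{yy'}$ be the
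part of $\sigma(y)J$ supported in $y'A_1$. Then (\ref{sys}) implies
$$v_{y'}=\sum_{y\in Y_1}\sigma(v_y)J_{yy'}\qquad(y'\in Y_1).$$
This is a system of the form (\ref{sys}) over $\Z A_1$, and the induction
hypothesis applies to it. We find $A_1$ and $Y_1$ in three cases.

\head{Case 1: $\sigma$ is not injective.} Take $A_1=\sigma(A)$ and
$Y_1=\supp J$.

\head{Case 2: all eigenvalues of $\sigma$ are roots of unity.} Replacing
$(\sigma,J)$ by a suitable $(\sigma^k,J_k)$ changes neither $P$ nor the fact that
$v$ is a solution. So assume that $\sigma$ is unipotent. Then $P$ is the fixed
subgroup of every positive power of $\sigma$. Choose a basis $a_1,\dots,a_\nu$ of
$A$ that begins with a basis of $P$ and satisfies
$\sigma(a_i)\in a_i\langle a_1,\dots,a_{i-1}\rangle$. Put
$A_1=\langle a_1,\dots,a_{\nu-1}\rangle$. Order $A$ lexicographically, comparing
the exponents of $a_\nu$ first. This order is preserved by $\sigma$.

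Let $f\ne0$ be a coordinate of a solution. Let $p$ be the largest element of
$\supp f$, and let $s_i$ be the largest element of $\supp b_i$ when $b_i\ne0$.
The largest terms in (\ref{scalar}) must cancel, so
$s_i\sigma^i(p)=s_j\sigma^j(p)$ for some $i<j$. The homomorphism
$p\mapsto\sigma^j(p)\sigma^i(p)^{-1}$ has kernel $P$. Thus $p$ lies in one of
finitely many computable cosets of $P$. The same holds for the smallest element
of $\supp f$. This bounds the exponent of $a_\nu$ on $\supp f$, and gives $Y_1$.

\head{Case 3: $\sigma$ is injective and has an eigenvalue $\lambda$ which is not
a root of unity.} As a $\Q[\sigma]$-module, $A\otimes\Q$ has a quotient
isomorphic to $\Q(\lambda)$. So there is a homomorphism $\pi$ from $A$ onto an
additive subgroup $\Lambda$ of finite index in the ring of integers of
$\Q(\lambda)$, with $\pi(\sigma(a))=\lambda\pi(a)$. Put $A_1=\ker\pi$. This
subgroup is invariant and contains $P$. For a solution $v\ne0$, put
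$X=\pi(\supp v)$. We must confine $X$ to a computable finite set. A {\it
constant} will mean a positive number computable from $\sigma$ and $J$,
independently of $v$.

Let $d=[\Q(\lambda):\Q]$, and let $\tau$ run over the $d$ complex embeddings of
$\Q(\lambda)$. Call $\tau$ {\it neutral} if $|\tau(\lambda)|=1$, and let $\kappa$
be the number of neutral embeddings. By Kronecker's theorem, some embedding
$\tau_+$ has $|\tau_+(\lambda)|>1$. The Minkowski embedding makes $\Lambda$ a
lattice in a real vector space $E_0\oplus E_1$, where $E_0$ corresponds to the
neutral embeddings and has dimension $\kappa$. Put
$$|x|_0=\max_{\tau\ \rm neutral}|\tau(x)|,\qquad
|x|_1=\max_{\tau\ \rm not\ neutral}|\tau(x)|,\qquad
\|x\|=\max(|x|_0,|x|_1).$$
Multiplication by $\lambda$ preserves $|\cdot|_0$. Let $c$ be a constant bounding
$\|\pi(a)\|$ on the supports of $J$ and of all the $b_i$. By (\ref{sys}),
\begin{equation}\label{pred}
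\text{every $p\in X$ equals $\lambda p'+s$ for some $p'\in X$ and some $s$ with
$\|s\|\le c$.}
\end{equation}

\smallskip\noindent{\it Step 1. There is a constant $C$ such that $|p|_1\le C$
for all $p\in X$.}

If $|\tau(\lambda)|<1$, then (\ref{pred}) gives
$\max_{p\in X}|\tau(p)|\le c/(1-|\tau(\lambda)|)$.

Now let $\omega=|\tau(\lambda)|>1$. Let $f\ne0$ be a coordinate of $v$, and let
$\rho$ be the maximum of $|\tau\pi(a)|$ on $\supp f$. Let $e$ be the largest
index in (\ref{scalar}) with $b_e\ne0$; clearly $e\ge1$. Since $\sigma$ is
injective, there is a complex number $\zeta$ of modulus 1 such that the
homomorphism $\eta(a)=\operatorname{Re}(\zeta\,\tau\pi(a))$ has maximum
$\omega^e\rho$ on $\supp\sigma^e(f)$. Define the degree of a non-zero element of
$\Z A$ as the maximum of $\eta$ on its support. Degrees add under multiplication,
since $\Z A$ is a domain. The term $b_e\sigma^e(f)$ has degree at least
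$\omega^e\rho-c$, and the other terms of (\ref{scalar}) have degree at most
$\omega^{e-1}\rho+c$. Hence $\rho\le2c/(\omega-1)$. This completes Step 1.

\smallskip
If $\kappa=0$, we are done. Otherwise it remains to bound
$r=\max_{p\in X}|p|_0$ by a constant.

\smallskip\noindent{\it Step 2. Two counts of lattice points.}

Let $\mu\geq 1$ be a constant such that every point of $E_0\oplus E_1$ is within
$\|\cdot\|$-distance $\mu$ of $\Lambda$. There are constants $\alpha,\beta$ such
that, for all $K\ge2\mu$ and $z\in E_0$,
\begin{align}
\#\{t\in\Lambda:\ |t|_1\le\mu,\ |t-z|_0\le K\}&\ge\alpha K^\kappa,\label{low}\\
\#\{y\in\Lambda:\ |y|_1\le\mu+C,\ |y|_0\le(c+1)K\}&\le\beta K^\kappa.\label{up}
\end{align}
Indeed, the $\mu$-balls in $E_0$ about the projections of the points in
(\ref{low}) cover the ball of radius $K-\mu$ about $z$. So we can take
$\alpha=(2\mu)^{-\kappa}$. Distinct points of $\Lambda$ are at distance at least
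1, as they are algebraic integers. So, by comparing volumes, we can take
$\beta=(2c+3)^\kappa(2\mu+2C+1)^{d-\kappa}$.

\smallskip\noindent{\it Step 3. If $r$ is large, then $X$ contains many distant
points.}

Fix an integer constant $\ell$ with $(\ell+1)\alpha>m\beta$. Let $\gamma>0$ be
the minimum of $|\tau(\lambda)^i-1|$ over neutral $\tau$ and $1\le i\le\ell$.
Choose $p_0\in X$ with $|p_0|_0=r$. By (\ref{pred}), there are
$p_1,\dots,p_\ell\in X$ with $|p_i-\lambda p_{i+1}|_0\le c$. For $i<j$ we have
$|p_i-\lambda^{j-i}p_j|_0\le\ell c$ and $|p_j|_0\ge r-\ell c$. Therefore
$$|p_i-p_j|_0\ge\gamma(r-\ell c)-\ell c.$$
Put $K=\lceil\sqrt r\,\rceil$. If $r$ exceeds a suitable constant, then
$K\ge2\mu$ and
\begin{gather}
|p_i-p_j|_0>2K\qquad(i\ne j),\label{far}\\
|\tau_+(\lambda)|^K>2C(2\mu+2r+2K)^{d-1}.\label{big}
\end{gather}
We assume these inequalities and derive a contradiction.

\smallskip\noindent{\it Step 4. The rank argument.}

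For $0\le i\le\ell$, put
$$\Omega_i=\{t\in\Lambda:\ |t|_1\le\mu,\ |\lambda^Kt+p_i|_0\le K\}.$$
These sets are disjoint by (\ref{far}). Multiplication by $\lambda^K$ is an
isometry of $E_0$, so (\ref{low}) applies to each of them. Their union $\Omega$
therefore has more than $m\beta K^\kappa$ elements. For $t\in\Omega_i$, put
$q_t=\lambda^Kt+p_i$. We claim that, for $t,t'\in\Omega$,
\begin{equation}\label{diag}
q_t-\lambda^Kt'\in X\quad\Longleftrightarrow\quad t=t'.
\end{equation}
If $t=t'$, the point in question is $p_i$. Conversely, if
$p_i+\lambda^K(t-t')\in X$, then Step 1 gives
$|\tau_+(\lambda)|^K|\tau_+(t-t')|\le2C$. All conjugates of $t-t'$ have modulus
at most $2\mu+2r+2K$. If $t\ne t'$, their product has modulus at least 1, so
$|\tau_+(t-t')|\ge(2\mu+2r+2K)^{1-d}$. This contradicts (\ref{big}), and proves
(\ref{diag}).

For $f\in\Z A$ and $q\in\Lambda$, let $f[q]$ be the part of $f$ supported in
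$\pi^{-1}(q)$. For $t\in\Omega_i$, choose $a_t\in\pi^{-1}(t)$ and an index $j(t)$
with $v_{j(t)}[p_i]\ne0$. Define a square matrix $\Theta$ over $\Z A$, indexed by
$\Omega$, by
$$\Theta_{t't}=\bigl(\sigma^K(a_{t'})\,v_{j(t)}\bigr)[q_t]
=\sigma^K(a_{t'})\cdot v_{j(t)}[q_t-\lambda^Kt'].$$
By (\ref{diag}), it is diagonal with non-zero diagonal entries. So its rank is
$\#\Omega$.

On the other hand, $\sigma^K(a_{t'})v=\sigma^K(a_{t'}v)J_K$, which gives
\begin{equation}\label{factor}
\Theta_{t't}=\sum_{y\in\Lambda}\ \sum_{l=1}^m
\sigma^K\bigl((a_{t'}v_l)[y]\bigr)\cdot(J_K)_{l,j(t)}[q_t-\lambda^Ky].
\end{equation}
The first factor does not depend on $t$, and vanishes unless $|y|_1\le\mu+C$. The
second factor does not depend on $t'$. Since $|\cdot|_0\le cK$ on
$\pi(\supp J_K)$ and $|q_t|_0\le K$, it vanishes unless $|y|_0\le(c+1)K$. Thus
the sum can be restricted to the set in (\ref{up}). Then (\ref{factor}) expresses
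$\Theta$ as a product of two matrices, the first of which has at most
$m\beta K^\kappa<\#\Omega$ columns. This is impossible.

So $r$ is bounded by a constant. This finishes Case 3 and the proof of Theorem
3.1. \eop

We return to the notation of the Introduction. Let $e$ be the order of $\sigma$
on $P$. Let $S_0\subseteq S$ be the ring generated by $B$ and by the coefficients
of the polynomials $\prod_{i=1}^e(z-\sigma^i(p))$ in $z$, where $p$ runs over a
basis of $P$ and its inverses. The ring $S_0$ is finitely generated. The ring
$\Z P$ is spanned over $S_0$ by the products of these elements $p$ with exponents
between $0$ and $e-1$.

\head{Lemma 3.2.} The solutions of any system (\ref{sys}) over $R$ form a
finitely generated $S_0$-module, and one can compute generators of it.

\head{Proof.} The rows supported in $YP$ form an $S_0$-module with an explicit
finite generating set $\{w_i\}$. The row $\sum s_iw_i$, with $s_i\in S_0$, is a
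solution if and only if $\sum s_i(w_i-\sigma(w_i)J)=0$. Apply Theorem 3.1 and
Lemma 2.2. \eop

\head{Proof of Theorem 1.1.} {\bf (i)} By Lemma 2.1, $g\in H$ if and only if
$D(g)$ satisfies (\ref{sys}). So Theorem 3.1 applies.

\smallskip\noindent{\bf (ii)} The map $D$ identifies $H\cap M'$ with the
$S$-module of solutions of (\ref{sys}) such that $v\xi=0$. This module is
torsion-free. It is finitely generated by Lemma 3.2, since $S_0$ is Noetherian.

To bound its rank, put $A_\infty=\sigma^n(A)$. This group contains $P$, and
$\sigma$ is injective on it. If $A_\infty=1$, then $\varphi^n(M)\subseteq M'$, so
$\varphi^{2n}(M)=1$ and $H=1$. Assume $A_\infty\ne1$, and let $\mathbb F$ be the
field of fractions of $\Z A_\infty$.

We first show that an element $f/g\ne0$ of $\mathbb F$ fixed by $\sigma$ is a
quotient of elements of $S$. Take $f,g$ coprime in $\Z A_\infty$. Then
$\sigma(f),\sigma(g)$ are coprime too, because $\Z A_\infty$ is a free module
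over $\sigma(\Z A_\infty)$. Hence $\sigma(f)=uf$ and $\sigma(g)=ug$ for one and
the same unit $u\in\pm A_\infty$. It follows that $\sigma$ permutes the finite
set $(\supp f)(\supp g)^{-1}$, which therefore lies in $P$. After dividing $f$
and $g$ by an element of $\supp g$, we have $f,g\in\Z P$. Multiplying both by
$\sigma(g)\cdots\sigma^{e-1}(g)$ puts both in $S$.

Now let $v_1,\dots,v_k\in D(H\cap M')$ be independent over $S$. Put
$v_i'=\sigma^n(v_i)$. These rows are independent over $S$, since $v_i=v_i'J_n$.
They satisfy $v_i'=\sigma(v_i')\sigma^n(J)$. Suppose that they are dependent over
$\mathbb F$, and take a shortest relation $\sum c_iv_i'=0$ with one coefficient
equal to 1. Then also $\sum\sigma(c_i)v_i'=0$, so $\sigma(c_i)=c_i$ for all $i$
by minimality. Clearing denominators gives a relation over $S$, a contradiction.
Finally, $v_i'\sigma^n(\xi)=0$ and $\sigma^n(\xi)\ne0$. Hence $k\le n-1$.

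\smallskip\noindent{\bf (iii)} The group $\bar H\subseteq P$ is finitely
generated abelian, hence finitely presented. So $H$ is finitely generated if and
only if $H\cap M'$ is a finitely generated $\Z\bar H$-module. If $\bar H$ has
finite index in $P$, this holds by (i). Conversely, suppose that it holds and
that $H\cap M'\ne1$. Then $H\cap M'$ contains a copy of $S$, so $S$ is a finitely
generated $\Z\bar H$-module. So is $\Z P$, which is finite over $S$. Hence
$\bar H$ has finite index in $P$.

If no eigenvalue is a root of unity, then $P=1$, $S=\Z$ and $H\subseteq M'$. The
last assertion thus follows from (ii). \eop

\head{Proof of Theorem 1.2.} We begin with (ii). Replacing $\varphi$ by
$g\mapsto w^{-1}\varphi(g)w$ and putting $h=w^{-1}u$, we reduce to the equation
\begin{equation}\label{tw}
\varphi(g)h=g.
\end{equation}
First solve $\sigma(a)\bar h=a$ in $A$. If there is no solution, then (\ref{tw})
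has none. Otherwise the solutions form a coset $a_0B$. Consider the system
$$v=\sigma(v)J+\sigma(a)D(h),\qquad a=\sigma(a)\bar h$$
in the unknown $(v,a)\in R^n\times R$. It has the form (\ref{sys}), with
$m=n+1$. By Lemma 3.2 we can compute generators of its $S_0$-module $W$ of
solutions. Hence we have generators of the image $L\subseteq R^2$ of $W$ under
the linear map $(v,a)\mapsto(a,\,a-v\xi)$.

By Lemma 2.1, the map $g\mapsto(D(g),\bar g)$ identifies the solutions of
(\ref{tw}) with the elements of $W$ such that $a\in A$ and $a-v\xi=1$. So the
images in $A$ of these solutions are exactly the elements $a_0t$ with $t\in B$
and $(a_0t,1)\in L$. Apply Lemma 2.2 to the rings $\Z B\subseteq S_0$ to compute
$$L_0=\{(s_1,s_2)\in(\Z B)^2:\ (a_0s_1,s_2)\in L\}.$$
Let $e_1,e_2$ be the images of $(1,0)$ and $(0,-1)$ in $(\Z B)^2/L_0$. The
condition on $t$ is $te_1=e_2$, and Lemma 2.3 decides whether such a $t$ exists.
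If it does, a solution of (\ref{tw}) can be found by enumeration, since $M$ has
solvable word problem.

For (i), take $h=1$ and $a_0=1$ above. Then $e_1=e_2$, and $\bar H$ is the
stabilizer of $e_1$. We compute its generators by Lemma 2.3, and find fixed
points above them by enumeration. Next, let $w_1,\dots,w_k$ generate the
solutions of (\ref{sys}) over $S_0$. The $S_0$-relations among the $w_i\xi$ give
generators of $D(H\cap M')$, and their preimages under $D$ can be found by
enumeration.

We can now tell whether $H=1$ and, by Theorem 1.1(iii), whether $H$ is finitely
generated. Suppose it is. If $H\cap M'=1$, we already have generators. Otherwise,
we add the conjugates of the module generators of $H\cap M'$ by a set of coset
representatives of $\bar H$ in $P$. These conjugates lie in $H$ because in this
case $B=P$: the subgroup $B\supseteq\bar H$ has finite index in $P$, and $A/B$ is
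torsion-free. They generate $H\cap M'$ over $\Z\bar H$. \eop

\head{Proof of Corollary 1.3.} Here $P=A$, $S=R$, and (\ref{sys}) reads
$v(J-I)=0$.

\smallskip\noindent{\bf (i)} The augmentation takes $D(g)$ to the vector of
exponents of $\bar g$. So elements with independent images in $A$ have
$R$-independent rows of derivatives. If $\bar H$ had finite index in $A$, then
$n$ independent rows would annihilate $J-I$, and $\varphi$ would be the identity.
By Theorem 1.1(iii), $H\cap M'=1$, so $H\cong\bar H$ is abelian. For $g,h\in H$,
the equality $D(gh)=D(hg)$ gives $(1-\bar h)D(g)=(1-\bar g)D(h)$. Hence $\bar H$
has rank at most 1.

\smallskip\noindent{\bf (ii)} Since $R$ is factorial, the solutions of
(\ref{sys}) are the rows $fw$, $f\in R$. Such a row lies in $D(M)$ if and only if
$1+f\delta\in A$. This settles the case $\delta=0$. If $\delta\ne0$, it shows
that $H\cap M'=1$ and $\bar H=\{a\in A:\delta\text{ divides }a-1\}$. Every
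$a\ne1$ is a power $b^k$, $k\geq1$, of a primitive element $b$. The factorization
of $b^k-1$ into irreducibles of $R$ is $\prod_{j\mid k}\Phi_j(b)$, where $\Phi_j$
is the $j$th cyclotomic polynomial. The assertion follows. \eop

\head{Proof of Proposition 1.4.} Choose $e\ge k$ divisible by 6, with $e>0$. Then
$\Phi_e(1)=1$. Put $t=\bar x_1$, $c=[x_1,x_2]$ and
$f=(1-\Phi_e(t))/(t-1)\in\Z[t]$. Define $\varphi$ by
$$x_1\mapsto cx_1,\quad x_2\mapsto c^f,\quad x_3\mapsto x_3x_4,\quad
x_4\mapsto x_4x_3x_4,\quad x_i\mapsto1\quad(i>4).$$
Then $P=\langle t\rangle$. A direct check shows that $[x_3,x_4]$ is fixed, so
$H\cap M'\ne1$.

The natural retraction onto $M_2=\langle x_1,x_2\rangle$ commutes with $\varphi$.
So $\bar H$ can be computed in $M_2$, whose commutator subgroup is the free
cyclic module generated by $c$. We have $\varphi(c)=c^{(t-1)f}$, whence
$$\varphi(c^ux_1^j)=c^{\,\sigma(u)(1-\Phi_e(t))+(t^j-1)/(t-1)}\,x_1^j.$$
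Thus $c^ux_1^j$ is fixed if and only if $u\in\Z[t^{\pm1}]$ and
$u\,\Phi_e(t)=(t^j-1)/(t-1)$. Such a $u$ exists exactly when $e$ divides $j$. So
$\bar H=\langle t^e\rangle$, and $H$ is finitely generated by Theorem 1.1(iii).

Suppose that $H$ has $d$ generators. After Nielsen transformations, one of them
maps to $t^e$ and the others lie in $M'$. These $d-1$ elements then generate
$H\cap M'$ over $\Z[t^{\pm e}]$. But $H\cap M'$ contains a copy of
$\Z[t^{\pm1}]$, so its rank over $\Z[t^{\pm e}]$ is at least $e$. Hence
$d\geq e+1>k$. \eop

\head{Proof of Theorem 1.5.} By the Davis--Putnam--Robinson--Matiyasevich theorem
\cite{Mat}, there is a polynomial
$p=\sum p_\alpha z^\alpha\in\Z[z_0,\dots,z_r]$ for which the set
$$\mathcal E=\{e\ge0:\ p(e,k_1,\dots,k_r)=0\text{ for some }k_1,\dots,k_r\in\Z\}$$
is not recursive. Put $U=\Z[y_0^{\pm1},\dots,y_r^{\pm1}]$ and
$\theta_i=y_i\,\partial/\partial y_i$. The operator
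$p(\theta)=p(\theta_0,\dots,\theta_r)$ multiplies the monomial $y^k$ by $p(k)$.
Hence $e\in\mathcal E$ is equivalent to each of the following:
\begin{align}
&p(\theta)f=0\ \text{ and }\ f+\sum_{i=1}^r(y_i-1)g_i=y_0^e
\ \text{ for some }f,g_1,\dots,g_r\in U;\label{inh}\\
&p(\theta)f=0\ \text{ and }\ \theta_0f=ef\ \text{ for some non-zero }f\in U.
\label{hom}
\end{align}
(The second equation in (\ref{inh}) is solvable for the $g_i$ exactly when
$f(y_0,1,\dots,1)=y_0^e$.)

We rewrite these as first-order systems. The unknown row $w\in U^a$ consists of
$g_1,\dots,g_r$ and of elements $f_\alpha$, one for each multi-index with
$|\alpha|\le\deg p$. Impose the equations
\begin{equation}\label{jet}
f_{\alpha+\varepsilon_i}-\theta_if_\alpha=0\qquad(|\alpha|<\deg p,\ 0\le i\le r),
\end{equation}
where the $\varepsilon_i$ are the unit vectors. They say that
$f_\alpha=\theta^\alpha f_0$. To these we add $r+2$ equations without
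derivatives. For (\ref{inh}), we add $\sum p_\alpha f_\alpha=0$,
$f_0+\sum(y_i-1)g_i=y_0^e$, and $r$ trivial equations. For (\ref{hom}), we add
$\sum p_\alpha f_\alpha=0$, $f_{\varepsilon_0}-ef_0=0$, and
$g_1=\dots=g_r=0$. In both cases the left-hand sides form a map
$$\mathcal L:U^a\to U^b,\qquad
\mathcal L(w)=wC+\sum_{i=0}^r\theta_i(w)C_i,$$
where $C,C_0,\dots,C_r$ are matrices over $U$. The $C_i$ come from (\ref{jet})
alone, so they are the same in both cases and for all $e$. The Leibniz rule gives
\begin{equation}\label{leib}
\mathcal L(y_iw)=y_i\mathcal L(w)+y_iwC_i.
\end{equation}

Let $Q$ be the free abelian group on $y_0,\dots,y_r,t_0,\dots,t_r$. It acts on
$V=U^a\oplus U^b$ as follows: $y_i$ acts by multiplication, and
$$t_i\cdot(w,z)=(w,\,z+wC_i).$$
These maps are invertible and commute with each other. The group $G=V\rtimes Q$ is
finitely generated, torsion-free and metabelian, and it does not depend on $C$.

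Define automorphisms $\sigma$ of $Q$ and $T$ of the additive group $V$ by
$$\sigma(t_i)=t_i,\qquad\sigma(y_i)=t_iy_i,\qquad
T(w,z)=(w,\,z+\mathcal L(w)).$$
Clearly $T$ commutes with each $t_i$. By (\ref{leib}),
$$T\bigl(y_i\cdot(w,z)\bigr)=\bigl(y_iw,\ y_iz+y_i\mathcal L(w)+y_iwC_i\bigr)
=t_iy_i\cdot T(w,z).$$
Hence $T(q\cdot v)=\sigma(q)\cdot T(v)$ for all $q\in Q$ and $v\in V$. So
$\varphi(vq)=T(v)\sigma(q)$ defines an automorphism of $G$. For $h=(0,z')\in V$
and $g=(w,z)q$, we have
\begin{equation}\label{crit}
\varphi(g)=hg\quad\Longleftrightarrow\quad
q\in\langle t_0,\dots,t_r\rangle\ \text{ and }\ \mathcal L(w)=z'.
\end{equation}

\smallskip\noindent{\bf (i)} Take the map $\mathcal L$ belonging to (\ref{inh}).
It does not depend on $e$, so neither does $\varphi$. Let $z_e\in U^b$ be the row
of right-hand sides of the system, and put $h_e=(0,z_e)$. By (\ref{crit}), the
equation $\varphi(g)=h_eg$ has a solution if and only if $e\in\mathcal E$.

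\smallskip\noindent{\bf (ii)} Take the map $\mathcal L$ belonging to (\ref{hom}).
The corresponding automorphism $\varphi_e$ is computable from $e$. By
(\ref{crit}),
$$\Fix\varphi_e=(\ker\mathcal L\oplus U^b)\rtimes\langle t_0,\dots,t_r\rangle.$$
If $e\notin\mathcal E$, then $\ker\mathcal L=0$. The $t_i$ act trivially on
$U^b$, so this group is abelian. If $e\in\mathcal E$, then $\ker\mathcal L$
contains a row $w$ with $f_0\ne0$. By (\ref{jet}), $-f_0$ is an entry of $wC_0$.
So $(w,0)$ does not commute with $t_0$, and the group is not abelian. \eop

\head{Proof of Corollary 1.6.} Let $G$ and $\varphi$ be as in the proof of
Theorem 1.5(i).

\smallskip\noindent{\bf (i)} Form $\Gamma=G\rtimes\langle s\rangle$, where
$sgs^{-1}=\varphi(g)$. The subgroup $V$ is abelian and normal in $\Gamma$. In
$\Gamma/V$ the $t_i$ are central and $[s,y_i]=t_i$, so $\Gamma/V$ is nilpotent of
class 2. The conjugates of $s$ are the elements $gsg^{-1}=g\varphi(g)^{-1}s$,
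$g\in G$. Therefore $h_e^{-1}s$ is conjugate to $s$ if and only if
$e\in\mathcal E$.

\smallskip\noindent{\bf (ii)} We use the fibre product device that goes back to
Mihailova; compare \cite{MNU}. By Hall's theorem \cite{Ha}, $G$ is the quotient
of some $M_k$ by the normal closure $N$ of finitely many elements
$r_1,\dots,r_l$. Lift $\varphi$ to an endomorphism $\tilde\varphi$ of $M_k$. For
$n\ge k+l$, define $\psi_1,\psi_2:M_n\to M_k\subseteq M_n$ by
$$\psi_1(x_i)=x_i,\quad\psi_2(x_i)=\tilde\varphi(x_i)\quad(i\le k);\qquad
\psi_1(x_{k+j})=r_j,\quad\psi_2(x_{k+j})=1\quad(j\le l),$$
and send any remaining generators to 1. The pairs $(\psi_1(g),\psi_2(g))$,
$g\in M_n$, are exactly the pairs $(g_0\rho,\tilde\varphi(g_0))$ with
$g_0\in M_k$ and $\rho\in N$. So, for $h\in M_k$, the equation
$\psi_2(g)=h\psi_1(g)$ is solvable in $M_n$ if and only if
$\varphi(g)=(hN)g$ is solvable in $G$. Now apply Theorem 1.5(i). \eop

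\begin{thebibliography}{99}\small

\bibitem{ABPS} S. A. Abramov, M. Bronstein, M. Petkov\v sek, C. Schneider, {\it
On rational and hypergeometric solutions of linear ordinary difference equations
in $\Pi\Sigma^*$-field extensions}, J. Symbolic Comput. {\bf 107} (2021), 23--66.

\bibitem{AP} S. A. Abramov, M. Petkov\v sek, {\it On polynomial solutions of
linear partial differential and ($q$-)difference equations}, in: CASC 2012,
Lecture Notes in Comput. Sci. {\bf 7442}, Springer, 2012, 1--11.

\bibitem{AL} W. W. Adams, P. Loustaunau, {\it An introduction to Gr\"obner
bases}, Amer. Math. Soc., 1994.

\bibitem{Ba} S. Bachmuth, {\it Automorphisms of free metabelian groups}, Trans.
Amer. Math. Soc. {\bf 118} (1965), 93--104.

\bibitem{BCM} G. Baumslag, F. B. Cannonito, C. F. Miller III, {\it Computable
algebra and group embeddings}, J. Algebra {\bf 69} (1981), 186--212.

\bibitem{BCR} G. Baumslag, F. B. Cannonito, D. J. S. Robinson, {\it The
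algorithmic theory of finitely generated metabelian groups}, Trans. Amer. Math.
Soc. {\bf 344} (1994), 629--648.

\bibitem{BMS} G. Baumslag, A. G. Myasnikov, V. Shpilrain, {\it Open problems in
combinatorial group theory}, on-line list,
{\tt shpilrain.ccny.cuny.edu/gworld/problems/probsol.html}.

\bibitem{BH} M. Bestvina, M. Handel, {\it Train tracks and automorphisms of free
groups}, Ann. of Math. {\bf 135} (1992), 1--51.

\bibitem{CDDM} F. Chyzak, T. Dreyfus, P. Dumas, M. Mezzarobba, {\it Computing
solutions of linear Mahler equations}, Math. Comp. {\bf 87} (2018), 2977--3021.

\bibitem{Fox} R. H. Fox, {\it Free differential calculus. I}, Ann. of Math. {\bf
57} (1953), 547--560.

\bibitem{Ha} P. Hall, {\it Finiteness conditions for soluble groups}, Proc.
London Math. Soc. (3) {\bf 4} (1954), 419--436.

\bibitem{IT} W. Imrich, E. C. Turner, {\it Endomorphisms of free groups and their
fixed points}, Math. Proc. Cambridge Philos. Soc. {\bf 105} (1989), 421--422.

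\bibitem{Ka} M. Kassabov, {\it An automorphism of a free metabelian group without
fixed points}, Comm. Algebra {\bf 32} (2004); arXiv:math/0311490.

\bibitem{Mat} Yu. V. Matiyasevich, {\it Hilbert's tenth problem}, MIT Press,
1993.

\bibitem{MNU} A. Myasnikov, A. Nikolaev, A. Ushakov, {\it The Post correspondence
problem in groups}, J. Group Theory {\bf 17} (2014), 991--1008.

\bibitem{No} G. A. Noskov, {\it On conjugacy in finitely generated metabelian
groups}, Mat. Zametki {\bf 31} (1982), 495--507.

\bibitem{RS} V. N. Remeslennikov, V. G. Sokolov, {\it Some properties of a Magnus
embedding}, Algebra and Logic {\bf 9} (1970), 342--349.

\bibitem{Ro} V. A. Roman'kov, {\it Equations in free metabelian groups}, Siberian
Math. J. {\bf 20} (1979), 469--471.

\bibitem{Roy} M. Roy, {\it Endo-twisted conjugacy and outer fixed points in
solvable Baumslag--Solitar groups}, arXiv:2602.11031.

\bibitem{Sh} V. Shpilrain, {\it Fixed points of endomorphisms of a free
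metabelian group}, Math. Proc. Cambridge Philos. Soc. {\bf 123} (1998);
arXiv:math/9605206.

\bibitem{VR} E. Ventura, V. A. Roman'kov, {\it The twisted conjugacy problem for
endomorphisms of metabelian groups}, Algebra i Logika {\bf 48} (2009), 157--173.

\end{thebibliography}

\end{document}
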